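\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

\title[Lorentzian Calder\'on problem without curvature bounds or sources]
{Lorentzian Calder\'on problem without curvature bounds or boundary sources}
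\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth time-dependent potential in the wave equation on a
Lorentzian cylinder is determined by the set of Neumann traces of the waves
that vanish on the boundary. No boundary source is applied, no curvature bound
is imposed, and nothing is assumed about the potential at early or late times.
The geometric hypothesis concerns one compact time slab, in which null
geodesics must exit transversally and have no cut points. Elsewhere there may
be caustics, trapping and horizons, and the potential is recovered on the
largest set that causality allows. In place of unique continuation, the proof
uses a compactness theorem in the exterior of the double null cone and a bound
on the rank of the jets of a Schwartz kernel.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\M,g)$ be a smooth connected Lorentzian manifold of dimension $1+n$,
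$n\ge2$, and signature $(-,+,\dots,+)$, whose boundary is timelike. Write
$\Box=-\operatorname{div}\nabla$ and let $\nu$ be the outward unit normal. The
Lorentzian Calder\'on problem asks whether a potential
$V\in C^\infty(\M;\mathbb C)$ is determined by
\[
\mathscr C(V)=\{(u,\p_\nu u)|_{\p\M}: u\in C^\infty(\M),\ (\Box+V)u=0\}.
\]
Alexakis, Feizmohammadi and Oksanen \cite[Theorem 1.2]{AFO1} proved that it
is, under a curvature bound and global hypotheses on geodesics. We remove the
curvature bound and confine the hypotheses on geodesics to one compact time
slab. We also replace $\mathscr C(V)$ by its slice
\[
\mathscr N(V)=\{\p_\nu u|_{\p\M}: u\in C^\infty(\M),\ (\Box+V)u=0,\
u|_{\p\M}=0\}.
\]
These data are passive. The observer records the waves that are already
present, and is not told which wave produced which trace.

As in \cite{AFO1}, we assume throughout:
\begin{enumerate}
\item[(H1)] $\M$ carries a smooth proper surjection $\tau:\M\to\R$ with
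timelike differential.
\end{enumerate}
Causal curves are understood to be Lipschitz and are considered up to
parametrization.

\begin{definition}
A non-constant null geodesic segment in $\M$ is \emph{simple} if it is nowhere
tangent to $\p\M$, contains no pair of conjugate points, and is the only causal
curve in $\M$ between its end points.
\end{definition}

Our only other hypothesis is the following conformally invariant one.
\begin{enumerate}
\item[(S)] There are $T_0<T_1<\dots<T_5$ such that every null geodesic segment
in $\{T_0\le\tau\le T_5\}$ is simple and meets at most one of the
hypersurfaces $\{\tau=T_i\}$.
\end{enumerate}
Let $\mathbb D$ be the union of the causal curves in $\M$ that have both end
points on $\p\M$. Our main result characterizes the pairs of potentials with
the same data.

\begin{theorem}\label{t0}
Suppose that (H1) and (S) hold, and let $V_1,V_2\in C^\infty(\M)$. The
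following are equivalent:
\[
\text{\rm(i) } \mathscr N(V_1)\subset\mathscr N(V_2),\qquad
\text{\rm(ii) } \mathscr C(V_1)=\mathscr C(V_2),\qquad
\text{\rm(iii) } V_1=V_2\text{ on }\mathbb D.
\]
\end{theorem}

\subsection{On the geometric hypothesis}

Let $\mathscr E_p$ be the set of points of $\M$ that are not causally related
to $p$. Besides (H1), the assumptions of \cite{AFO1} are these.
\begin{enumerate}
\item[(H2)] For some $K\in\R$,
$g(R(X,Y)Y,X)\le K(g(X,X)g(Y,Y)-g(X,Y)^2)$ for all $X,Y$. If $K>0$, the
supremum of the lengths of spacelike geodesics is less than $\pi/(2\sqrt K)$.
\item[(H3)] Two points on a null geodesic are joined by no other piecewise
smooth causal path. For each $p\in\M$, $\exp_p$ maps the spacelike vectors in
its domain diffeomorphically onto $\mathscr E_p$.
\item[(H4)] Every null geodesic leaves $\M$ in both directions.
\item[(H5)] No null geodesic has contact of infinite order with $\p\M$.
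\end{enumerate}

\begin{corollary}\label{cor1}
Suppose that (H1) and (H3)--(H5) hold and that null geodesics have no
conjugate points. The last condition is a consequence of (H2). Then
$\mathscr N(V_1)\subset\mathscr N(V_2)$ implies $V_1=V_2$ on $\M$.
\end{corollary}

Recall that a compact Riemannian manifold is called simple if its boundary is
strictly convex and the exponential map at each point is a diffeomorphism from
its domain onto the manifold.

\begin{corollary}\label{cor2}
Let $(M_0,g_0)$ be simple and let $T>5\operatorname{diam}(M_0,g_0)$. Let $g$ be
any Lorentzian metric on $\R\times M_0$ for which $dt$ and the boundary are
timelike, and which is conformal to $-dt^2+g_0$ for $0\le t\le T$. Then
$\mathscr N(V)$ determines $V$ on $\mathbb D$.
\end{corollary}

\subsection{Previous literature}

The Boundary Control method of Belishev \cite{Bel} rests on Tataru's unique
continuation theorem \cite{Ta}, and extends to coefficients that are analytic
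in time \cite{Es}. For smooth coefficients unique continuation can fail
\cite{Al}, and observability can fail even under the geometric control
condition \cite{LLZ}. Smooth time-dependent potentials can also be recovered
when the light ray transform is known to be injective, see for example
\cite{St,FIKO}.

The closest works are \cite{AFO1} and its sequel \cite{AFO2}. The sequel
weakens (H2) to a sign condition on the curvature of null planes, and allows
small perturbations of such metrics. See \cite{GO} for vector bundles. Both
papers prove unique continuation from $\p\M\cap\mathscr E_p$ to
$\mathscr E_p$, and use it to recognize the waves that focus at $p$. We take
the idea of studying these waves from \cite{AFO1}.

A second approach uses progressing waves and estimates for traces on null
hypersurfaces. It was developed for time-dependent coefficients by Krishnan,
Rakesh and Senapati \cite{KRS1,KRS2}. Oksanen, Rakesh and Salo \cite{ORS} used
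it to determine compactly supported perturbations of the Minkowski metric, one
of the two metrics being close to it. Filippas and Oksanen \cite{FO} used it to
determine a potential, with Lipschitz stability and without curvature bounds,
in a region foliated by smooth null cones. There the potential has compact
support in spacetime and the Cauchy data are given on a hypersurface enclosing
the support, so that initial and final data are available. Our last step, in
Section~\ref{sec_prop}, is a localized variant of this approach. The main
difficulty in Theorem~\ref{t0} is to find a time at which that step can start.

For passive measurements with time-independent coefficients we refer to
\cite{Fe,KL}, and for sources and receivers on disjoint sets to \cite{LO}.
Causal obstructions to the recovery of a metric are given in \cite{OS}.

Two questions are not settled here. We do not prove the conjecture of
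\cite{AFO1} that unique continuation to $\mathscr E_p$ holds without (H2). We
show instead that the inverse problem does not need it. Also, we do not know
whether (S) can be replaced by the non-trapping condition (H4) alone.

\subsection{Outline of the key ideas}

Matching Neumann traces gives a map from the waves for $V_1$ to the waves for
$V_2$. On Cauchy data at a fixed time it has the form $\mathrm{Id}+Z$, with $Z$
pseudodifferential, and we need to show that $Z$ is smoothing.

Let $z(x,y)$ be the kernel of $Z$. Each column $\p_y^\alpha z(\cdot,y)$
generates a wave that is not seen on the boundary outside the double cone of
$y$. We prove that such waves, of a given order, form a finite dimensional
space, that its dimension is upper semicontinuous in $y$, and that their leading
singularities at $y$ are even or odd. Parity then forces $Z$ to be smoothing
near the boundary. From this we deduce that the rows of $z$ have the same
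property as the columns, up to finitely many linear conditions.

Consequently, wherever $Z$ is smoothing, the jets of all the columns span a
space of bounded dimension. At the edge of this region, semicontinuity produces
singular waves whose jets obey the same constraint. Rescaling turns them into
translates of one homogeneous function, and Euler's identity shows that such
translates have independent jets. Hence the region has no edge.

\section{Local-in-time results}\label{sec_local}

Choose a timelike vector field tangent to $\p\M$ on which $d\tau=1$. By (H1)
its flow identifies $\M$ with $\R\times M_0$, where $M_0$ is compact and
connected, $t=\tau$, the slices are spacelike and $\p_t$ is timelike. We write
$J^\pm_\M$ for causal futures and pasts in $\M$, and set
\[
P_j=\Box+V_j,\qquad W=V_2-V_1 .
\]
In the next two theorems we assume (H1), (S) and
$\mathscr N(V_1)\subset\mathscr N(V_2)$.

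\begin{theorem}\label{t_slab}
$W=0$ on $\{T_2\le t\le T_3\}$.
\end{theorem}

\begin{theorem}\label{t_prop}
If $W=0$ on $\{T_2\le t\le T_3\}$, then $W=0$ on
$\{t\ge T_2\}\cap J^-_\M(\p\M)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t0}]
Clearly (ii) implies (i). The two theorems above and the time reverse of the
second one show that (i) implies (iii).

Assume (iii). By (S) the slab $\{T_2\le t\le T_3\}$ lies in $\mathbb D$. Hence
$\mathbb D$ coincides with $J_\M^-(\p\M)$ for $t\ge T_2$ and with
$J^+_\M(\p\M)$ for $t\le T_3$. Given a smooth solution of $P_1u=0$, let $w$ be
the smooth solution of $P_2w=-Wu$, $w|_{\p\M}=0$, that vanishes in the slab.
By finite speed of propagation $w=0$ on $\mathbb D$, which is a neighborhood of
$\p\M$. Thus $u+w$ solves $P_2(u+w)=0$ and has the Cauchy data of $u$ on
$\p\M$. By symmetry, (ii) follows.
\end{proof}

\subsection{Organization of the paper}
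Section~\ref{sec_ex} proves the corollaries. Section~\ref{sec_geo} contains
geometric preliminaries and Section~\ref{sec_comp} the compactness theorem.
The operator $Z$ is studied in Section~\ref{sec_Z}. Theorems~\ref{t_slab}
and~\ref{t_prop} are proved in Sections~\ref{sec_slab} and~\ref{sec_prop}. We
use freely the solvability of the mixed problem \cite[Theorem 24.1.1]{Ho},
finite speed of propagation, the calculus of conormal distributions and Fourier
integral operators, and propagation of singularities with its accompanying
estimates \cite[Chapters 18, 23, 25, 26]{Ho}.

\section{Manifolds satisfying (S)}\label{sec_ex}

In Corollary~\ref{cor2}, geodesics of $g_0$ are the unique minimizers between
their end points, have no conjugate points and are transversal to the boundary.
So (S) holds with $T_i=iT/5$.

\begin{proof}[Proof of Corollary~\ref{cor1}]
By (H4), $\mathbb D=\M$. It remains to verify (S). Exit times are upper
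semicontinuous, so by (H4) the null geodesics meeting a given slice stay in a
compact set. We can therefore choose the $T_i$ one after another.

\emph{Conjugate points.} Assume (H2), and let $Y$ be a Jacobi field orthogonal
to a null geodesic $\gamma$. Then $g(Y,Y)\ge0$ and
$g(Y,Y)''=2g(Y',Y')-2g(R(Y,\dot\gamma)\dot\gamma,Y)\ge0$. If $Y$ vanishes
twice, it is tangent to $\gamma$ between the zeros, and so it is zero.

\emph{Transversality.} Let $\rho\ge0$ be a boundary defining function. We claim
that $\Hess\rho(X,X)\le0$ for null $X\in T_b\p\M$. Otherwise
$\Hess\rho(X',X')>0$ for some spacelike $X'\in T_b\p\M$. For small $\epsilon$,
the vector $\epsilon X'$ is then a boundary point of the domain of $\exp_b$,
while its image is an interior point of $\mathscr E_b\cap\M^{\rm int}$. This
contradicts (H3). The functions $\rho$ and $d\rho(X)$ have independent
differentials on the bundle of null vectors where they both vanish. So along a
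null geodesic the claim gives, locally, $\rho''\le C(|\rho|+|\rho'|)$. At a
tangency of a segment in $\M$, (H5) would give $\rho=cs^m+O(s^{m+1})$ for
$s\ge0$, with $c>0$ and $m\ge2$. This violates the inequality.

\emph{Lipschitz curves.} Write $a\ll b$ if a future piecewise smooth timelike
path in $\M$ joins $a$ to $b$. If $a\ll b$ and a Lipschitz causal curve
$(t,x(t))$ runs from $b$ to $c$, then $a\ll c$. Indeed, let
$\delta(t)=\epsilon(e^{C(t(c)-t)}-1)$, with $C$ large and $\epsilon$ small. The
curve $(t-\delta(t),x(t))$ is uniformly timelike and starts in the
chronological future of $a$. It can be replaced by a timelike polygon in charts
where $M_0$ is convex. The time reversed statement holds too.

Let now $\beta$ be a causal curve joining the end points of a null geodesic
segment. By (H3) and the above, no two points of $\beta$ are related by $\ll$.
If $\beta\subset\p\M$, it is thus a null geodesic of $\p\M$. Otherwise a maximal
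interior arc of $\beta$ is a null geodesic of $\M$, transversal to $\p\M$. If
$\beta$ continued beyond a boundary end point of this arc, it would not be a
null geodesic near that point. Cutting the corner would give a timelike
geodesic which is close to a piece of the arc, and lies in $\M$ by
transversality. So $\beta$ is smooth in both cases, and (H3) applies to it.
\end{proof}

\section{An extension and its null cones}\label{sec_geo}

Embed $M_0$ in its double $N$. Extend $g$, $V_1$ and $V_2$ smoothly to
$\tM=\R\times N$, keeping the slices spacelike and $\p_t$ timelike. Then $\tM$
is globally hyperbolic. The symbols $J^\pm$ and $I^\pm$ refer to $\tM$, and
$J=J^+\cup J^-$. Causal curves parametrized by $t$ are locally uniformly
Lipschitz, so the causal relations of both $\M$ and $\tM$ are closed.

Call a null geodesic segment \emph{cut-free} if it has no conjugate points and
is the only causal curve in $\tM$ between its end points. Single points count
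as cut-free.

\begin{lemma}\label{l_ext}
Null geodesic segments close to a cut-free one are cut-free. The extension can
be chosen so that all null geodesic segments in $\M\cap\{T_0\le t\le T_5\}$ are
cut-free.
\end{lemma}

\begin{proof}
We use the following standard fact. Let null segments $\gamma_k$ converge to a
segment $\gamma$ without conjugate points, or to a point. If causal curves
$\beta_k$ with the same end points as $\gamma_k$ also converge to $\gamma$, then
$\beta_k=\gamma_k$ for large $k$. Indeed, $\beta_k$ lifts through the
exponential map at its initial point, and by the Gauss lemma a lifted causal
curve that ends on the null cone is a ray, as in
\cite[Proposition 4.5.1]{HE}. Together with compactness of causal curves, this
gives the first claim.

Let $h$ be a Riemannian metric on $N$, and let $\chi\ge0$ be smooth with zero
set $M_0$. Put $g_k=g+k\chi h$. Suppose that for each $k$ some null segment
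$\gamma_k$ in $\M\cap\{T_0\le t\le T_5\}$ shares its end points with another
$g_k$-causal curve $\beta_k$. The $\beta_k$ are $g$-causal, and along a
subsequence $\gamma_k\to\gamma$ and $\beta_k\to\beta$. The spatial velocity of
$\beta$ vanishes where $\chi>0$, so $\beta\subset\M$. By (S), $\beta=\gamma$,
which contradicts the above fact. So we may replace $g$ by some $g_k$.
\end{proof}

We fix such an extension. If a cut-free segment runs from $p$ to $q\ne p$, then
near $q$ the set $J(y)$, for $y$ near $p$, is bounded by a smooth null
hypersurface that depends smoothly on $y$.

Let $I\subset(T_0,T_5)$ be an open interval. Call $y\in\M$ \emph{admissible} for
$I$ if $t(y)\in I$ and all null geodesics of $\M$ that meet $\{t=t(y)\}$ lie in
$\{t\in I\}$. This is an open condition on $t(y)$. By (S) it holds for
$I=(T_0,T_5)$ if $t(y)\in[T_1,T_4]$, and for $I=(T_1,T_4)$ if
$t(y)\in[T_2,T_3]$. Define the open set
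\[
\mathcal O_y=\{t\in I\}\setminus(\M\cup J(y))\subset\tM .
\]

\begin{lemma}\label{l_rays}
Let $y$ be admissible and let $\gamma$ be an inextendible null geodesic of
$\tM$. If $y\notin\gamma$, then $\gamma$ meets $\mathcal O_y$. If $y\in\gamma$,
then $y$ is an interior point of a cut-free segment of $\gamma$ with end points
$q_\pm\in\{t\in I\}\setminus\M$.
\end{lemma}

\begin{proof}
Let $x\in\gamma$ have $t(x)=t(y)$. If $x\notin\M$, then $x\in\mathcal O_y$.
Otherwise let $[b_-,b_+]$ be the component of $x$ in $\gamma\cap\M$. It is
cut-free, lies in $\{t\in I\}$, and both $b_\pm$ are limits of points of
$\gamma\setminus\M$ lying beyond them. This gives the second claim. If
$y\notin\gamma$ and both $b_\pm$ were in $J(y)$, there would be a second causal
curve from $b_-$ to $b_+$, through $y$. As $J(y)$ is closed, the first claim
follows.
\end{proof}

\section{Compactness in the exterior of the double null cone}\label{sec_comp}

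Fix $I$, and let $P$ be $P_1$ or $P_2$. Given an admissible $y$, we identify a
solution of $Pu=0$ on $\tM$ with
\[
\bu=(u_0,u_1)=(u,\p_tu)|_{t=t(y)}\in\mathcal D'(N)^2,
\]
and we write $y$ also for its projection to $N$. We work in a fixed chart of
$N$. The pair $\bu$ is \emph{conormal at $y$} if it is smooth away from $y$ and,
after multiplication by a fixed cutoff equal to one near $y$,
$\hat u_i(\xi)=e^{-\mathrm iy\cdot\xi}a_i(\xi)$ with an amplitude
$a=(a_0,a_1)$ in some class $\mathbf S^r=S^{r-1}_{1,0}\times S^r_{1,0}$. For an
integer $m\ge0$ put
\[
\cH^m=H^{1-m-\frac{n+1}2}(N)\times H^{-m-\frac{n+1}2}(N).
\]
Bounded sets of amplitudes in $\mathbf S^r$, $r<m+\frac12$, give precompact sets
in $\cH^m$. Define
\[
\cN_y=\{\bu\text{ conormal at }y: u=0\text{ on }\mathcal O_y\},\qquad
\cP_y=\{\bu:\supp\bu\subset\{y\}\}\subset\cN_y .
\]
A superscript $m$ denotes intersection with $\cH^m$. The dimension of $\cP_y^m$
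does not depend on $y$.

\begin{theorem}\label{t_comp}
Let $y_k\to y_0$ be admissible, and let $\bu_k\in\cN^m_{y_k}$ be bounded in
$\cH^m$. Then, for large $k$, the $\bu_k$ are bounded in $C^\infty$ away from
$y_0$, and for $|\xi|\ge1$ their amplitudes have the form $a_k^{\rm h}+a_k'$.
Here $a'_k$ is bounded in $\mathbf S^{m-3/4}$, $a_k^{\rm h}$ is bounded in
$C^\infty(\R^n\setminus0)$, and
\begin{equation}\label{parity}
a^{\rm h}_{k,i}(\lambda\xi)=\lambda^{m-1+i}a^{\rm h}_{k,i}(\xi)
\qquad\text{for all }\lambda\in\R\setminus0,\quad i=0,1 .
\end{equation}
In particular, a subsequence converges in $\cH^m$ to an element of
$\cN^m_{y_0}$.
\end{theorem}

It will be essential that \eqref{parity} includes negative $\lambda$.

\subsection{Proof of Theorem~\ref{t_comp}}
We drop the index $k$. All operators below depend smoothly on $y$ near $y_0$,
and all bounds are uniform for large $k$. We write $\equiv$ for equality modulo
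sequences that are bounded in $C^\infty$.

\smallskip\noindent\emph{Step 1: two traces.}
Each compact subset of $\mathcal O_{y_0}$ lies in $\mathcal O_y$ for large $k$.
By Lemma~\ref{l_rays} and propagation of singularities, $u\equiv0$ microlocally
away from the null bicharacteristics through $y_0$. This gives the bound away
from $y_0$.

Fix a null geodesic $\gamma$ through $y_0$. Take $q_\pm\in J^\pm(y_0)$ as in
Lemma~\ref{l_rays}, and let $\Sigma_\pm$ be the time slices through them. Label
the null lines of $T_y^*\tM$ close to the direction of $\gamma$ as
$\R\xi_\theta$, with $\theta\in\R^{n-1}$ and $\xi_\theta(\p_t)>0$. Near $q_\pm$
choose coordinates $(v,\theta)$ on $\Sigma_\pm$, with dual variables
$(\omega,\eta)$, so that $J^\pm(y)=\{v\ge0\}$ and the bicharacteristic from
$(y,\omega\xi_\theta)$ restricts to $(0,\theta;\pm\omega,0)\in T^*\Sigma_\pm$.
Put $\Lambda=\{v=0,\ \eta=0\}$. Let $f_\pm$ be the traces of $u$ on
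$\Sigma_\pm$, cut off near $q_\pm$. They are conormal to $\{v=0\}$, and
\begin{equation}\label{onesided}
\supp f_\pm\subset\{v\ge0\}.
\end{equation}

Over $(q_\pm,dv)$ there are two null covectors. One belongs to $\gamma$, and the
bicharacteristic of the other misses $y_0$. The parametrix for the Cauchy
problem therefore gives $f_-\equiv Tf_+$ near $q_-$. Here $T$ is a classical
elliptic Fourier integral operator of order zero, associated with the canonical
transformation
\[
(v,\theta;\omega,\eta)\mapsto(v',\theta';\omega',\eta')
\]
obtained by following the bicharacteristics close to $\gamma$ from $\Sigma_+$
to $\Sigma_-$. We claim that
\begin{equation}\label{quadratic}
v'+v=-Q_\theta(\eta/\omega)+O(v^2+|v||\eta/\omega|+|\eta/\omega|^3)
\end{equation}
with a positive definite quadratic form $Q_\theta$.

We have $\omega'dv'+\eta'\cdot d\theta'=\omega\,dv+\eta\cdot d\theta$. On
$\Lambda$ this gives $dv'=-dv$. Differentiating it in $\eta$ at $v=0$,
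$\omega=1$, $\eta=0$ gives $\p_\eta^2v'=(\p_\eta\eta')^t\,\p_\eta\theta'$. The
first factor is invertible because $(v',\eta')$ are defining functions of
$\Lambda$ and $dv'=-dv$. The second is invertible because there are no
conjugate points. Finally, let $v=0$ and let $\eta\ne0$ be small. The
corresponding null segment is cut-free, ends in $J^+(y)$ and misses $y$. It
cannot start in $J^-(y)$, so $v'<0$. This proves the claim.

\smallskip\noindent\emph{Step 2: symbols.}
Let $(\tau_\pm(\xi),\xi)$ be the two null covectors at $y$ over
$\xi\in T_y^*N$. Define a symbol on the null cone by
\begin{equation}\label{sigma}
\sigma(\tau_\pm(\xi),\xi)=a_1(\xi)-\mathrm i\tau_\mp(\xi)a_0(\xi).
\end{equation}
The solution with data $(0,\delta_y)$ has $\sigma=1$. Its traces are classical
elliptic conormal distributions supported in $\{v\ge0\}$. Their principal
amplitudes are thus $c_\pm(\theta)(\omega-\mathrm i0)^\mu$, with $c_\pm\neq0$ and
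$\mu=(n-3)/2$. Divide $f_\pm$ by $c_\pm$ and modify $T$ accordingly. Since the
transport equation is linear, the amplitude of $f_\pm$ is then
\begin{equation}\label{traces}
(\omega-\mathrm i0)^\mu\,\sigma(\pm\omega\xi_\theta)
\end{equation}
modulo symbols of one order lower. So $T$ acts on principal amplitudes by
$\omega\mapsto-\omega$, followed by multiplication by a unimodular factor that
depends only on the sign of $\omega$. In particular, with adjoints taken in
$L^2(dv\,d\theta)$, the principal symbol of $T^*T$ is $1$ on $\Lambda$.

Let $\cA^{s,l}$ consist of the classical pseudodifferential operators of order
$s+l$ whose symbol terms $b_{s+i}$ of degree $s+i$ vanish to order $i$ on
$\Lambda$, for $1\le i\le l$. By Taylor's formula these are the sums of products
of an operator of order $s$ with at most $l$ first order operators
characteristic on $\Lambda$. Near $\Lambda$ the latter can be taken from
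$Y=(vD_v,D_\theta)$. Thus $\cA^{s,l}\cA^{s',l'}\subset\cA^{s+s',l+l'}$, and by
Egorov's theorem conjugation by $T$ preserves these classes. An element of
$\cA^{s,l}$ acts on principal amplitudes $e(\theta,\omega)$ by
\[
e\mapsto\sum_{j+|\alpha|\le l}\frac{(\mathrm i\p_\omega)^j}{j!\,\alpha!}
\Big(\p_v^j\p_\eta^\alpha b_{s+j+|\alpha|}\big|_\Lambda\,D_\theta^\alpha e\Big).
\]
Reading off the coefficients, we see that
\begin{equation}\label{normal}
\text{an element of $\cA^{s,l}$ whose action is zero belongs to
$\cA^{s-1,l+1}$.}
\end{equation}

\smallskip\noindent\emph{Step 3: conormal bounds.}
Put $\|f\|_{s,l}=\sum_{|\alpha|\le l}\|Y^\alpha f\|_{H^s}$. The operator
$v\in\cA^{-1,1}$ acts as $\mathrm i\p_\omega$, so $T^{-1}vT+v\in\cA^{-2,2}$ by
\eqref{normal}. As $T^*T-1\in\cA^{-1,1}$, also
\[
L=-T^*vT-v+C_0v^2\in\cA^{-2,2}.
\]
For large $C_0$, \eqref{quadratic} shows that the principal symbol of $L$ has a
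positive definite Hessian in $(v,\eta/\omega)$ on $\Lambda$. Hence near
$\Lambda$ we have $L=\sum B_i^*L_{ij}B_j$ modulo $\cA^{-2,1}$, where
$B=(v,\langle D\rangle^{-1}D_\theta)$ and $(L_{ij})$ has order zero and a
positive definite principal symbol. For $w\in L^2$ microlocalized near
$\Lambda$, G{\aa}rding's inequality gives
\begin{equation}\label{garding}
c\|w\|_{-1,1}^2\le-(vTw,Tw)-((v-C_0v^2)w,w)+C\|w\|_{-1,0}^2 .
\end{equation}

Let
$\|\bu\|_{s,l}=\sum_{|\alpha|=|\beta|\le l}
\|(x-y)^\alpha\p^\beta\bu\|_{H^s\times H^{s-1}}$,
computed after the cutoff near $y$. Fix an integer $s<-m-\frac{n+1}2$. Each
$\bu$ is conormal and lies in $\cH^m$, so by interpolation $\|\bu\|_{s+1,l}$ is
finite for all $l$. We show by induction on $l$ that $\|\bu\|_{s,l}$ is bounded
uniformly in $k$. This holds for $l=0$. Assume it for $l$.

Let $\chi(v,\theta)$ be a cutoff of small support, contained in
$\{|v|<1/C_0\}$, that equals one near the point of $\gamma$. For $|\alpha|\le l$
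set
\[
A_\pm=(\pm1)^{s+1}\chi\,(D_v-\mathrm i)^{s+1}Y^\alpha .
\]
These operators preserve support in $\{v\ge0\}$. They belong to $\cA^{s+1,l}$
microlocally near $\Lambda$, and $f_\pm\equiv0$ microlocally elsewhere. By
\eqref{normal}, $A'=TA_+T^{-1}-A_-\in\cA^{s,l+1}$. So $w=A_+f_+$ satisfies
\[
Tw=A_-f_-+e,\qquad e\equiv A'f_- .
\]
By \eqref{onesided}, $((v-C_0v^2)w,w)\ge0$, and $Tw=e$ for $v<0$. Also $e\equiv0$
on $\{|v|\ge\epsilon\}$ for any $\epsilon>0$. Hence
\[
-(vTw,Tw)\le\int_{v<0}|v||e|^2
\le C\epsilon\|f_-\|^2_{s,l+1}+C_\epsilon .
\]
The inductive hypothesis bounds $\|w\|_{-1,0}$. Summing \eqref{garding} over
$\alpha$ gives
\[
\|\chi f_+\|_{s,l+1}^2\le C\epsilon\|f_-\|^2_{s,l+1}+C_\epsilon .
\]
By Egorov's theorem, $\|f_-\|_{s,l+1}\le C(\|\bu\|_{s,l+1}+1)$. Likewise
$\|\bu\|_{s,l+1}\le C(\sum\|\chi f_+\|_{s,l+1}+1)$, where the sum is over
finitely many $\gamma$ whose neighborhoods cover all null directions at $y_0$.
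Taking $\epsilon$ small completes the induction. It follows that the amplitudes
are bounded in $\mathbf S^{j+1/4}$ for some integer $j\ge m$.

\smallskip\noindent\emph{Step 4: the leading term.}
Let $h_\pm(v,\theta)=(\chi(D_v-\mathrm i)^{-\mu}f_\pm)(\pm v,\theta)$, and restrict
$\theta$ to the interior of $\{\chi(0,\cdot)=1\}$. Then $h_\pm$ is supported in
$\{\pm v\ge0\}$. By \eqref{traces}, both have the amplitude
$\sigma(\omega\xi_\theta)$ modulo a bounded set in $S^{j-3/4}$. For $v>0$ we
have $h_+=h_+-h_-$, and therefore
\[
|\p_v^i\p_\theta^\beta h_+|\le C_{i\beta}\,v^{-j-1/4-i},\qquad v>0 .
\]
Define a distribution $h'$ in $v$, with parameter $\theta$, by
\[
\langle h',\psi\rangle=\int_0^\infty h_+(v,\theta)
\Big(\psi(v)-\sum_{i<j}\psi^{(i)}(0)\frac{v^i}{i!}\Big)\,dv .
\]
Its Fourier transform is bounded in $S^{j-3/4}$, as one sees by splitting the
integral at $v=1/|\omega|$ and integrating by parts. The difference $h_+-h'$ is
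supported in $\{v=0\}$. Its Fourier transform is thus a polynomial in $\omega$,
bounded in $S^{j+1/4}$. Consequently
\[
\sigma(\omega\xi_\theta)=c(\theta)\omega^j\quad
\text{modulo a bounded set in }S^{j-3/4},
\]
for both signs of $\omega$, with $c$ bounded in $C^\infty$. If $j>m$, then
$\bu\in\cH^m$ forces $c=0$, and we repeat the step with $j-1$ in place of $j$.
At $j=m$ we solve \eqref{sigma} for $a$. As $\tau_\pm(-\xi)=-\tau_\mp(\xi)$, we
obtain \eqref{parity}.

Finally, a subsequence converges in $\cH^m$ to a pair conormal at $y_0$. The
solutions converge as distributions, so the limit vanishes on
$\mathcal O_{y_0}$. \qed

\subsection{Semicontinuity and profiles}
Call a family of subspaces $\cL_y\subset\cN_y$, indexed by a set of admissible
points, \emph{closed} if $y_k\to y$, $\bu_k\in\cL^m_{y_k}$ and $\bu_k\to\bu$ in
$\cH^m$ imply $\bu\in\cL_y$. The family $\cN_y$ is closed.

For $\bu\in\cN_y^m$ with $m\ge1$, its \emph{profile} $(\phi_0,\phi_1)$ is the
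inverse Fourier transform of $a^{\rm h}$, restricted to $\R^n\setminus0$. By
\eqref{parity}, each $\phi_i$ is smooth, positively homogeneous of the negative
degree $1-i-m-n$, and even or odd.

\begin{corollary}\label{c_usc}
Let $\cL_y\supset\cP_y$ be a closed family.
\begin{enumerate}
\item[(a)] $\dim\cL^m_y$ is finite and upper semicontinuous. If $y_k\to y$ and
$\dim\cL^m_{y_k}=\dim\cL^m_y$, then along a subsequence each $\bu\in\cL_y^m$ is
a limit of some $\bu_k\in\cL^m_{y_k}$.
\item[(b)] If $y_k\to y$, $\cL_{y_k}^m\ni\bu_k\to\bu$, $m\ge1$ and
$r_k\downarrow0$, then
$r_k^{n+m-1+i}u_{k,i}(y_k+r_k\,\cdot)\to\phi_i$ in $C^\infty(\R^n\setminus0)$,
where $(\phi_0,\phi_1)$ is the profile of $\bu$.
\item[(c)] If all elements of $\cL_y^j$ have zero profile for $1\le j\le m$,
then $\dim(\cL_y^m/\cP_y^m)\le\dim\cN_y^0$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{t_comp}, unit balls are compact, and orthonormal systems in
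$\cL^m_{y_k}$ subconverge to orthonormal systems in $\cL^m_y$. This gives (a).
In (b) the $a_k^{\rm h}$ converge to $a^{\rm h}$, and the remaining terms
contribute $O(r_k^{3/4})$. In (c), a zero profile means that $a^{\rm h}$ is a
polynomial. So $\cL_y^j=\cP_y^j+\cL_y^{j-1}$.
\end{proof}

\section{The comparison operator}\label{sec_Z}

From now on $\mathscr N(V_1)\subset\mathscr N(V_2)$. Unless otherwise stated,
$\cN_y$ refers to $P_2$ and $I=(T_0,T_5)$.

\subsection{Construction}
The first lemma is the classical argument of \cite{RT,BLR}.

\begin{lemma}\label{l_inv}
Let $X=\{T_i<t<T_j\}\subset\tM$ with $i<j$. The space $\mathcal I(X)$ of
distributions on $X$ that are supported in $\M$ and solve $P_2w=0$ is finite
dimensional and consists of smooth functions. Let $\ell$ be a finite family of
test functions separating its elements. If $w_k$ are supported in $\M$,
$\ell(w_k)=0$ and $P_2w_k\to0$ in $H^{s-1}_{\rm loc}(X)$, then $w_k\to0$ in
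$H^s_{\rm loc}(X)$.
\end{lemma}

\begin{proof}
By (S), every null geodesic of $\tM$ meets $X\setminus\M$. Propagation of
singularities gives the smoothness. For a compact slab $K\subset X$ and $w$
supported in $\M$, it also gives
\[
\|w\|_{H^s(K)}\le C\big(\|P_2w\|_{H^{s-1}(K')}+\|w\|_{H^{s-1}(K')}\big)
\]
with a larger compact slab $K'$. By the Cauchy problem, each seminorm of $w$ in
$H^s_{\rm loc}$ is bounded by $\|w\|_{H^s(K)}$ and a seminorm of $P_2w$ in
$H_{\rm loc}^{s-1}$. By Rellich's theorem, a sequence with $\|w_k\|_{H^s(K)}=1$
and $P_2w_k\to0$ thus subconverges to a non-zero element of $\mathcal I(X)$.
Both remaining claims follow.
\end{proof}

Take $X=\{T_0<t<T_5\}$. Let $\mathcal D_j$ be the Fr\'echet space of smooth
solutions of $P_ju=0$ on $\M\cap X$ that vanish on $\p\M$. They extend uniquely
to such solutions on $\M$, and their extensions by zero satisfy
\begin{equation}\label{jump}
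P_j(1_\M u)=(\p_\nu u)\,\delta_{\p\M}.
\end{equation}
For $u\in\mathcal D_1$ there is an element of $\mathcal D_2$ with the same
Neumann trace, unique modulo $\mathcal I(X)$. Let $\mathcal Ru$ be the one for
which $w=1_\M(\mathcal Ru-u)$ satisfies $\ell(w)=0$, where $\ell$ is now a
basis of the dual of $\mathcal I(X)$. The map
$\mathcal R:\mathcal D_1\to\mathcal D_2$ is linear. Since $P_2w=-W1_\M u$, it is
continuous by Lemma~\ref{l_inv} and the closed graph theorem.

Let $\Sigma=\{t_0\}\times M_0^{\rm int}$ consist of admissible points. For
$\bff\in C_c^\infty(\Sigma)^2$, let $u\in\mathcal D_1$ have the Cauchy data
$\bff$, and put $U_1=1_\M u$ and $U_2=1_\M\mathcal Ru$. Let $\rho$ be a boundary
defining function. By \eqref{jump},
\begin{equation}\label{U12}
P_2U_2=P_1U_1,\qquad \rho P_1U_1=0,\qquad
\supp P_1U_1\subset\p\M\cap J(\supp\bff).
\end{equation}
Define $Z$ by requiring that $\bff+Z\bff$ be the Cauchy data of $U_2$ on
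$\{t_0\}\times N$.

Near $t=t_0$, $U_1$ is the solution on $\tM$ with data $\bff$. For $F$ supported
away from $t=t_0$, Green's formula expresses $\int U_1F$ as a pairing of $\bff$
with the Cauchy data of a smooth Dirichlet solution with source $F$. So
$\bff\mapsto U_1$ extends continuously from each Sobolev space, with fixed
compact support, into some $H^s_{\rm loc}(X)$. By Lemma~\ref{l_inv} the same
holds for $U_2$. Thus $Z$ and \eqref{U12} extend to
$\bff\in\mathcal E'(\Sigma)^2$.

If $\bff\in\cP_y$, then $U_2$ solves $P_2U_2=0$ on $X\setminus J(y)$. This set is
the domain of dependence of $\{t=t_0\}\setminus\{y\}$ in $X$. There $U_2$ agrees
with the solution on $\tM$ with the same Cauchy data, which therefore vanishes
on $\mathcal O_y$. Together with the next lemma, this gives
\begin{equation}\label{columns}
Z\cP_y\subset\cN_y,\qquad y\in\Sigma .
\end{equation}

Let $H$ be the Hamilton field of the principal symbol of $\Box$. On null
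covectors over admissible interior points, define $\alpha$ by
$H\alpha=-\mathrm iW$, with $\alpha=0$ where the geodesic reaches $\p\M$ in the
future. It is smooth and homogeneous of degree $-1$.

\begin{lemma}\label{l_psdo}
The kernel of $Z$ is smooth off the diagonal in $N\times\Sigma$, and on $\Sigma$
the operator $Z$ is a classical pseudodifferential matrix of orders
$\left(\begin{smallmatrix}-1&-2\\0&-1\end{smallmatrix}\right)$. Its principal
symbol has the eigenvectors $(1,\mathrm i\tau_\pm)$ with the eigenvalues
$\alpha_\pm=\alpha(y;\tau_\pm,\xi)$.
\end{lemma}

\begin{proof}
Let $\bff\in\mathcal E'(\Sigma)^2$. Near $t=t_0$ we have $P_2U_2=0$. By (S), a
null geodesic through $\{t=t_0\}\setminus\Sigma$ has points outside $\M$ at times
arbitrarily close to $t_0$. So $U_2$ is smooth near that set.

Follow a null bicharacteristic from $\Sigma$ to the future until just after it
crosses $\p\M$. The crossing is transversal. In a conic neighborhood of this
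segment there is a classical operator $A=1+B\rho$, with $B$ of order $-1$, such
that $P_2A=AP_1$ microlocally. Indeed, at each order this is a transport
equation for $H$. We solve it with zero data on $\{\rho=0\}$, so that the
solution is divisible by $\rho$. The first equation shows that the principal
symbol of $A-1$ equals $\alpha$ on null covectors. By \eqref{U12},
\[
P_2(U_2-AU_1)=-B\rho P_1U_1=0\quad\text{microlocally}.
\]
Both $U_j$ vanish outside $\M$, so $U_2-AU_1$ is microlocally smooth along the
segment.

Thus, microlocally and modulo smooth functions, $Z$ is the composition of the
solution operator for $P_1$ on $\tM$, the operator $A-1$ and the Cauchy trace.
This composition is pseudodifferential with the stated principal symbol. The
remainder maps $\mathcal E'$ to $C^\infty$, and so has a smooth kernel.
\end{proof}

Let $\Omega\subset\Sigma$ be the open set of points near which $Z$ is
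smoothing, and let $S=\Sigma\setminus\Omega$. We call the points of $S$
\emph{singular}. The set $S$ is the closure of the open set over which some
homogeneous term of the symbol is non-zero. Since $H\alpha=-\mathrm iW$,
\begin{equation}\label{Wzero}
W=0\ \text{ on any open subset of $\M^{\rm int}$ consisting of admissible
non-singular points.}
\end{equation}

\begin{lemma}\label{l_many}
For $y$ in a dense subset of $S$ and all $m$, the space $Z\cP_y\cap\cH^m$ has
$m+1$ elements that are linearly independent modulo $\cP_y$.
\end{lemma}

\begin{proof}
Let $U$ be a coordinate neighborhood that meets $S$. Some entry of $Z$ is of
negative order on $U$ and is not smoothing there. Indeed, if the first row is
smoothing, then $\alpha_\pm=0$ and all entries have negative order. Let
$b(y,\xi)$ be the first homogeneous term of this entry that does not vanish
identically over $U$, and take $y\in U$ with $b(y,\cdot)\neq0$. Then $y\in S$.

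Apply $Z$ to $\p_1^j\delta_y$, $0\le j\le m$, placed in the relevant component.
We get elements of $\cH^m$, and one of their components has the leading
amplitude $(\mathrm i\xi_1)^jb(y,\xi)$. This is not a polynomial. If it were, then,
as $b$ is smooth for $\xi\ne0$ and $n\ge2$, the polynomial would be divisible by
$\xi_1^j$, and $b$ would be a non-zero polynomial of negative degree. The
degrees are distinct, so the claim follows.
\end{proof}

\subsection{Near the boundary}
For $F\in C_c^\infty(\M^{\rm int}\cap X)$, let $E_jF\in\mathcal D_j$ be the
retarded minus the advanced Dirichlet solution of $P_ju=F$. It is supported in
$J_\M^+(\supp F)\cup J_\M^-(\supp F)$.

\begin{lemma}\label{l_collar}
There are a neighborhood $\mathcal U$ of $\p\M\cap\{T_1\le t\le T_4\}$ in $\M$
without singular points, and a finite dimensional space
$\mathcal F\subset\mathcal D_2$, such that $\mathcal RE_1F-E_2F\in\mathcal F$
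for all $F\in C_c^\infty(\mathcal U\cap\M^{\rm int})$.
\end{lemma}

\begin{proof}
By a partition of unity it suffices to work near one boundary point $b$.
Elements of $\cN_b$ vanish on $N\setminus M_0$. By Corollary~\ref{c_usc}(b)
their profiles vanish in a half-space, and by parity they vanish everywhere.
With $m=\dim\cN_b^0$, parts (c) and (a) give $\dim(\cN_y^m/\cP_y^m)\le m$ for all
$y\in\M$ near $b$. By \eqref{columns} and Lemma~\ref{l_many} there are no
singular points near $b$. By \eqref{Wzero}, $W=0$ near $b$ in $\M$.

Choose $\epsilon>0$ so small that $J(b)\cap\{|t-t(b)|\le\epsilon\}$ lies in a
convex normal neighborhood of $b$ in whose intersection with $\M$ we have
$W=0$. Consider the compact sets
\[
K^\pm=J^\pm_\M(b)\cap\{t=t(b)\pm\epsilon\}.
\]
Let $\Gamma(y,q)=g(\exp_y^{-1}q,\exp_y^{-1}q)$. For $q\in K^\pm$ we have
$\Gamma(b,q)\le0$. If equality holds, the only causal curve from $b$ to $q$ is a
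null geodesic. It then lies in $\M$, so $\exp_b^{-1}q$ points strictly inward by
(S). The derivative of $\Gamma(\cdot,q)$ at $b$ in the direction $-\nu$ is then
$2g(\exp_b^{-1}q,\nu)<0$. By compactness there is an admissible interior point
$y^*$ near $b$ with $K^\pm\subset I^\pm(y^*)$.

Let $F$ be supported in a small enough neighborhood of $b$, and put
$\Phi=\mathcal RE_1F-E_2F$. For $|t-t(b)|\le\epsilon$ we have $E_1F=E_2F$. For
$|t-t(b)|\ge\epsilon$ both are supported in $J(y^*)$, because the causal
relation of $\M$ is closed. So $\p_\nu\Phi=\p_\nu(E_1F-E_2F)$ is supported in
$J(y^*)$. As in the proof of \eqref{columns}, the Cauchy data of $1_\M\Phi$ at
time $t(y^*)$ generate a solution that vanishes on $\mathcal O_{y^*}$. These
data are smooth, since $\Phi$ has zero Cauchy data on $\p\M$ near that time.
They therefore lie in the finite dimensional space $\cN^0_{y^*}$, and they
determine $\Phi$.
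\end{proof}

\subsection{A bound on the rank}
Let now $t_0\in[T_2,T_3]$. By Lemma~\ref{l_collar}, $S$ is compact and
$\Omega\ne\emptyset$. An element $\mu\in\cP_x$ acts on pairs that are smooth
near $x$, as a linear functional of their jets at $x$. Let $Z^t$ be the transpose
of $Z$.

\begin{proposition}\label{p_rank}
There is an integer $d$ such that $\dim Z^t\cP_x\le d$ for all $x\in\Omega$.
\end{proposition}

\begin{proof}
Let $\mu\in\cP_x$ act on solutions through their Cauchy data on $\Sigma$, and
assume that it annihilates $\mathcal F$. This amounts to at most
$\dim\mathcal F$ conditions. Define a distribution $\psi$ on
$\M^{\rm int}\cap X$ by $\langle\psi,F\rangle=\mu(\mathcal RE_1F)$. As
$E_1P_1F=0$, we have $P_1\psi=0$. If $F$ is supported in
$\mathcal U\setminus J(x)$, Lemma~\ref{l_collar} gives
$\langle\psi,F\rangle=\mu(E_2F)=0$. So the extension of $\psi$ by zero solves
$P_1\psi=0$ on $\{T_1<t<T_4\}\setminus J(x)$.

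The element $u\in\mathcal D_1$ with data $\bff\in C_c^\infty(\Sigma)^2$ equals
$E_1[P_1,\chi]u$, where $\chi(t)$ passes from $0$ to $1$ close to $t_0$. Thus
$\langle\psi,[P_1,\chi]u\rangle=\mu(\bff+Z\bff)$. By Green's formula the left
side is the symplectic pairing of $\bff$ with the Cauchy data of $\psi$. Hence
these data are $\mathcal J(\mu+Z^t\mu)$, where $\mathcal J$ is a fixed invertible
matrix of differential operators on $\Sigma$.

Let $\widehat\cN_x$ be the space $\cN_x$ for $P_1$ and $I=(T_1,T_4)$. Since
$x\in\Omega$, $Z^t\mu$ is smooth. By the first paragraph,
$\mathcal J(\mu+Z^t\mu)$ vanishes near $\p M_0$ and belongs to $\widehat\cN_x$.
As $\mathcal J\mu\in\cP_x$, we get $\mathcal JZ^t\mu\in\widehat\cN_x^{\,0}$. By
Corollary~\ref{c_usc}(a), the dimension of this space is bounded on the compact
set $\overline\Sigma$.
\end{proof}

\section{Proof of Theorem~\ref{t_slab}}\label{sec_slab}

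We need two elementary lemmas. A smooth function is \emph{flat} at a point if
it vanishes there with all its derivatives.

\begin{lemma}\label{l_euler}
Let $\phi\in C^\infty(\R^n\setminus0)$, $n\ge2$, be positively homogeneous of
degree $-a<0$, and even or odd. Let $z_0,\dots,z_d\in\R^n$ be distinct, and let
$\mathbb H$ be an open hemisphere of unit vectors. Suppose that for each
$e\in\mathbb H$ there are arbitrarily large $\lambda$ such that
$\sum c_i\phi(\cdot-z_i)$ is flat at $\lambda e$ for some $c\ne0$, which may
depend on $e$ and $\lambda$. Then $\phi=0$.
\end{lemma}

\begin{proof}
Let $\psi_i=\phi(\cdot-z_i)$. Euler's identity gives
\[
(z\cdot\nabla+a+j)(z_i\cdot\nabla)^j\psi_i=(z_i\cdot\nabla)^{j+1}\psi_i .
\]
So if $\sum c_i\psi_i$ is flat at a point, then so is
$\sum c_i(z_i\cdot\nabla)^j\psi_i$ for every $j$. Choose $l$ with $c_l\neq0$.
Applying constant coefficient operators to these sums, we find that
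\[
\sum_ic_i\prod_{j\ne l}\big((z_i-z_j)\cdot\nabla\big)\psi_i
=c_l\prod_{j\ne l}\big((z_l-z_j)\cdot\nabla\big)\psi_l
\]
is flat there too. With $Q=\prod_{i<j}(z_i-z_j)\cdot\nabla$, we obtain
$(Q\phi)(\lambda e-z_l)=0$. By homogeneity, letting $\lambda\to\infty$ gives
$Q\phi=0$ on $\mathbb H$. By parity, $Q\phi=0$ on $\R^n\setminus0$. All
derivatives of $\phi$ decay at infinity. We can therefore remove the factors of
$Q$ one at a time, by integrating along lines that miss the origin.
\end{proof}

\begin{lemma}\label{l_scale}
Let $G$ be a component of $\Omega$, and let $\p G\subset S$ be its boundary in
$\Sigma$. Suppose that $y_0\in\p G$ lies on the boundary of a coordinate ball
contained in $G$. Then there are $y_k\to y_0$, $r_k\to0$, points
$y_k^0,\dots,y_k^d\in\p G$ and an open hemisphere $\mathbb H$ such that:
\begin{enumerate}
\item[(a)] $(y_k^i-y_k)/r_k\to z_i$, where the $z_i$ are distinct;
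\item[(b)] for each $e\in\mathbb H$ there are arbitrarily large $\lambda$ with
$y_k+r_k\lambda e\in G$ for infinitely many $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take interior points of $S$ converging to $y_0$, and let $C_k$ be their
components in $\Sigma\setminus G$. Each $C_k$ is closed and contains a ball. Let
$y_k$ be a point of $C_k$ nearest to $y_0$. Then $y_k\in\p G$ and $y_k\to y_0$.

Since $G$ is connected, it meets all spheres centered at $y_k$ of radius less
than a fixed constant. Spheres are connected because $n\ge2$. So each of them
either meets $\p G$ or lies in $G$. All sufficiently small ones meet $C_k$, and
hence $\p G$.

Choose $\rho_k\downarrow0$ with $|y_k-y_0|/\rho_k\to0$. Let $j_k\ge0$ be the least
integer such that the spheres of radii $2^{-j}\rho_k$, $j_k\le j\le j_k+d$, all
meet $\p G$. Put $r_k=2^{-j_k}\rho_k$. Along a subsequence, (a) holds with
$|z_i|=2^{-i}$, and $j_k$ is either bounded or tends to infinity. In the first
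case the given ball rescales to a half-space through the origin, and (b)
follows. In the second case fix $l\ge0$. For large $k$, minimality of $j_k$
shows that one of the spheres of radii $2^{l+1}r_k,\dots,2^{l+d+1}r_k$ lies in
$G$. So (b) holds with any hemisphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_slab}]
By \eqref{Wzero} it suffices to show that $S=\emptyset$ for each
$t_0\in[T_2,T_3]$. Suppose not. For $y\in S$ define
\[
\cL_y=\{\bu\in\cN_y:\ \mu(\bu)=0\text{ whenever }x\in\Omega,\
\mu\in\cP_x\text{ and }Z^t\mu=0\}.
\]
This family is closed, since convergence in Theorem~\ref{t_comp} holds in
$C^\infty$ away from the limit point. It contains $\cP_y$, and it contains
$Z\cP_y$ by \eqref{columns}. By Proposition~\ref{p_rank},
\begin{equation}\label{jets}
\text{at each $x\in\Omega$, the jets of any $d+1$ elements of
$\textstyle\bigcup_{y\in S}\cL_y$ are linearly dependent.}
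\end{equation}

Let $m_1=\max_{y\in S}\dim\cN_y^0$. By Lemma~\ref{l_many} and
Corollary~\ref{c_usc}(a), $\dim(\cL^{m_1}_y/\cP^{m_1}_y)\ge m_1+1$ for
\emph{every} $y\in S$. By Corollary~\ref{c_usc}(c), for every $y\in S$ some
$\cL_y^m$ with $1\le m\le m_1$ has an element with non-zero profile.

Let $G$ be a component of $\Omega$. As $\Sigma$ is connected, $\p G\ne\emptyset$.
Take a point of $\p G$ where $\sum_{m\le m_1}\dim\cL_y^m$ is least among the
points of $\p G$. By upper semicontinuity, each summand is constant on $\p G$
near it. Let $y_0$ be a point of $\p G$ nearest to a sufficiently close point of
$G$. Then Lemma~\ref{l_scale} applies at $y_0$, and the summands are constant on
$\p G$ near $y_0$.

Choose $1\le m\le m_1$ and $\bu\in\cL_{y_0}^m$ whose profile has a non-zero
component $\phi$. By Corollary~\ref{c_usc}(a), after passing to a subsequence
there are $\bu_k^i\in\cL^m_{y_k^i}$ converging to $\bu$, for $0\le i\le d$. The
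proof of Lemma~\ref{l_scale} shows that its conclusions persist along
subsequences. By Corollary~\ref{c_usc}(b), the relevant component of
$\bu_k^i(y_k+r_k\,\cdot)$, multiplied by a power of $r_k$ that does not depend on
$i$, converges to $\phi(\cdot-z_i)$ in $C^\infty(\R^n\setminus\{z_i\})$.

Take $e$ and $\lambda>\max|z_i|$ as in Lemma~\ref{l_scale}(b). By \eqref{jets},
for infinitely many $k$ there is a unit vector $c_k$ such that
$\sum_ic_{k,i}\bu_k^i$ is flat at $y_k+r_k\lambda e$. If $c$ is a limit point of
the $c_k$, then $\sum c_i\phi(\cdot-z_i)$ is flat at $\lambda e$.
Lemma~\ref{l_euler} gives $\phi=0$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t_prop}}\label{sec_prop}

Fix $T\in(T_2,T_3)$. Let $\M_T=\M\cap\{t\ge T\}$ and $K=\supp(W|_{\M_T})$, so
that $K\subset\{t\ge T_3\}$. We suppose that $J^+(K)$ meets $\p\M$ and derive a
contradiction. The use of progressing waves and of the energy flux through a
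null hypersurface follows \cite{KRS1,KRS2,ORS,FO}.

\subsection{A finite rank identity}
Let $v\in C^\infty(\M_T)$ solve $P_2v=0$ and vanish for large $t$. No boundary
condition is imposed on $v$. Let $z$ solve
\begin{equation}\label{zeq}
P_1z=Wv\text{ on }\M_T,\qquad z|_{\p\M}=0,\qquad z=0\text{ for large }t .
\end{equation}
We claim that there are finitely many $u^i\in\mathcal D_1$, independent of $v$,
such that
\begin{equation}\label{finite}
\|(z,\p_tz)|_{t=T}\|_{H^1\times L^2}\le C\sum_i\Big|\int_{\M_T}Wvu^i\Big| .
\end{equation}

Given $u\in\mathcal D_1$, let $u_2$ be a Dirichlet solution for $P_2$ on $\M$
with the same Neumann trace. On $\{T_2<t<T_3\}$ the difference $w=u_2-u$ lies in
the finite dimensional space of Lemma~\ref{l_inv}. So for $u$ in a subspace of
finite codimension we can choose $u_2$ with $w=0$ on that slab. For such $u$,
Green's formula gives $\int_{\M_T}Wuv=-\int_{\M_T}(P_2w)v=0$. Let the $u^i$ span
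a complement of this subspace.

For any $u\in\mathcal D_1$, the integral $\int_{\M_T}Wvu$ is the symplectic
pairing of the Cauchy data of $z$ and $u$ at $t=T$. Hence the pairings with the
$u^i$ are injective on the linear space of all possible data of $z$. That space
is then finite dimensional, and \eqref{finite} follows.

\subsection{The first arrival}
The set $J^+(K)$ is closed. Let $b$ be a point of $J^+(K)\cap\p\M$ with least
$t$, and let $B=\M\cap\{t=t(b)\}$. Let $\gamma$ be the null geodesic through $b$
that is orthogonal to $\p B$ and leaves $\M$ in the future direction. It is
transversal to $\p\M$. A point $q$ of $\gamma$ slightly after $b$ lies on
$\p J^+(B)$, and is reached from $B$ only along $\gamma$. As
$\M\cap\{t>t(b)\}\subset I^+(B)$, we get
\[
J^-(q)\cap\M\cap\{t\ge t(b)\}=\{b\}.
\]
So every causal curve from $K$ to $q$ meets $\p\M$ exactly at $b$, and follows
$\gamma$ from there. None of these curves is timelike. Hence
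$K\cap I^-(q)=\emptyset$, and all of them are segments of $\gamma$.

Let $p$ be the earliest point of $K\cap J^-(q)$. The above also holds for points
slightly after $q$, so the segment $[p,q]$ has no conjugate points
\cite[Proposition 4.5.12]{HE}, and it is cut-free. By Lemma~\ref{l_ext}, so is
$[p',q]$ for $p'\in\gamma$ slightly before $p$. We may assume that $t(p')>T$ and
$[p',b)\subset\M^{\rm int}$. Fix $q'\in\gamma$ between $b$ and $q$.

Let $D_s$ be the causal past of the point obtained by translating $q$ by $s$ in
time. In a thin tube around $[p',q']$, and for small $|s|$, we have
$D_s=\{\varphi\le s\}$. Here $\varphi$ is smooth, $d\varphi\ne0$ and
$g(d\varphi,d\varphi)=0$. We take the tube to consist of integral curves of
$\nabla\varphi$, each running from $\{t=t(p')\}$ to $\{t=t(q')\}$ and crossing
$\p\M$ once, transversally. Let $H_s$ be the part of $\{\varphi=s\}$ in the tube
and in $\M^{\rm int}$.

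The set $K\cap D_s$ is empty for $s<0$, and it shrinks to a subset of $[p,b]$ as
$s\downarrow0$. Since $n\ge2$, it follows that
\begin{equation}\label{small}
|K\cap H_s|\to0\quad\text{as }s\downarrow0,
\end{equation}
where measures and norms on $H_s$ come from an auxiliary Riemannian metric.

\subsection{The estimate}
Let $0\le s<s'$ be small, and let $f_0\in C_c^\infty((s,s'))$ be non-negative with
integral one. Put $f_{j+1}(r)=-\int_r^\infty f_j$. All constants below are
independent of $s$, $s'$ and $f_0$. With
$\mathcal Ta=-2g(\nabla\varphi,\nabla a)+(\Box\varphi)a$ we have
\[
P_j(a\,f(\varphi))=(\mathcal Ta)f'(\varphi)+(P_ja)f(\varphi).
\]
In the tube solve $\mathcal Ta_0=0$ and $\mathcal Ta_{j+1}=-P_2a_j$, with
compactly supported data at $t=t(q')$ and with $a_0\ne0$ on $\gamma$. Let
$\chi(t)$ vanish near $t(q')$, and equal one up to a time after which the tube is
outside $\M$. From $\chi\sum_{j\le L}a_jf_j(\varphi)$ subtract the solution on
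$\tM\cap\{t\ge t(p')\}$ with the source $\chi(P_2a_L)f_L(\varphi)$ that vanishes
for large $t$. Continue the result to earlier times as a solution.

This gives a smooth $v$, supported in $D_{s'}$, with $P_2v=0$ on $\M_T$. The
source is bounded in $C^{L-1}$. So for large $L$, energy estimates and Sobolev
embedding give
\begin{equation}\label{v}
|v-a_0f_0(\varphi)|\le C\quad\text{on }\M\cap\{t\ge t(p')\}.
\end{equation}
Note that $Wv$ is supported in $K\cap D_{s'}$, which lies in the tube.

Let $z$ solve \eqref{zeq}. Let $c$ solve $\mathcal Tc=Wa_0$ in the part of the
tube inside $\M$, with $c=0$ on $\p\M$. On $\M\cap\{t\ge t(p')\}$ the function
$z-cf_1(\varphi)$ satisfies the Dirichlet condition and is supported in $D_{s'}$.
Moreover
\[
P_1(z-cf_1(\varphi))=W(v-a_0f_0(\varphi))-(P_1c)f_1(\varphi)
\]
is bounded. So $z-cf_1(\varphi)$ is bounded in $H^1$, and it vanishes for
$\varphi>s'$. As $f_1(s)=-1$, we conclude that $z|_{H_s}\to-c|_{H_s}$ in
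$L^2_{\rm loc}$ when $s'\downarrow s$.

Now apply the forward energy estimate to $z$ in $D_s\cap\M_T$, with the
multiplier $\p_t$. There is no flux through $\p\M$. The flux through the achronal
Lipschitz hypersurface $\p D_s$ is non-negative, and on $H_s$ it controls the
tangential derivatives. In $D_s\cap\M_T$ we have $|Wv|\le C|W|$ by \eqref{v}.
Using \eqref{finite}, we get
\[
\|z\|_{H^1(H_s)}\le C\|W\|_{L^2(D_s\cap\M_T)}
+C\sum_i\Big|\int_{\M_T}Wvu^i\Big| .
\]
Let $s'\downarrow s$. The operator $\mathcal T$ is tangential to $H_s$, and
$|a_0|$ is bounded below on $K\cap H_s$. By \eqref{v} and weak lower
semicontinuity,
\[
\|W\|_{L^2(H_s)}\le C\|c\|_{H^1(H_s)}
\le C\|W\|_{L^2(D_s\cap\M_T)}+C\|W\|_{L^1(H_s)} .
\]
By \eqref{small} and the Cauchy--Schwarz inequality, the last term can be
absorbed for small $s$. Therefore
\[
\|W\|^2_{L^2(H_s)}\le C\int_0^s\|W\|^2_{L^2(H_r)}\,dr .
\]
Gr\"onwall's inequality gives $W=0$ on $D_s\cap\M_T$ for some $s>0$. This set is
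a neighborhood of $p$ in $\M$, which contradicts $p\in K$. \qed

\end{document}
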